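\documentclass[reqno,12pt]{amsart}
\usepackage{mathrsfs, amssymb, amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\SM}{\mathscr{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ot}{\otimes}

\title{The PI-exponent of associative algebras in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We show that Amitsur's conjecture on the integrality of the PI-exponent, a theorem in characteristic zero \cite{GZ}, is false over every field of characteristic $p>0$. We also find all exponents of algebras satisfying the multilinear identities of $2\times2$ matrices. The irrational ones are the Jones indices $4\cos^2(\pi/\ell)$, where $\ell\ge5$ is a power of $p$.

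The approach comes from Chen and Przytycki \cite{CP}. Following Lickorish, they bound the rank of a Gram matrix of chord diagrams, at special values of its parameters, by inserting Jones-Wenzl idempotents and counting the diagrams that survive. Here the diagrams encode multilinear polynomials, and null vectors of the Gram matrix, reduced modulo $p$, become polynomial identities.

\section{The PI-exponent in characteristic $p$}

Let $\A$ be an associative algebra over a field $F$, not necessarily unital. Its \emph{codimension} $c_n(\A)$ is the dimension of the space of multilinear polynomials in non-commuting variables $x_1,\ldots,x_n$, modulo those that vanish identically on $\A$. Regev \cite{Re} proved that $c_n(\A)$ is exponentially bounded if $\A$ satisfies a non-trivial identity.

\begin{conj}[S.~A.~Amitsur]\label{amitsur}
If $\A$ satisfies a non-trivial polynomial identity, then $\exp(\A)=\lim_n c_n(\A)^{1/n}$ exists and is an integer.
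\end{conj}

The conjecture is usually stated in characteristic zero, where it was proved by Giambruno and Zaicev \cite{GZ}; see \cite{GJ} for torsion-free rings. It fails for non-associative algebras \cite{GMZ}. To our knowledge the associative case in positive characteristic has remained open. The closest work is that of Razmyslov \cite{Ra}, who built varieties peculiar to characteristic $p$ from trace identities, and of Kemer \cite{Ke}, who described the multilinear components of the prime subvarieties of the variety of $2\times2$ matrices. The algebras $\A_\ell$ below are of this kind, and we do not claim them as new. Our contribution is the growth of the codimensions, for prime and non-prime subvarieties alike.

From now on $F$ has characteristic $p>0$ and $M=M_2(F)$. Let $d_\ell(m)$ be the number of Dyck paths of length $2m$ and height at most $\ell-2$. Thus $d_1(m)=0$, and $d_\infty(m)$ is the Catalan number. For finite $\ell$, diagonalizing the adjacency matrix of a path with $\ell-1$ vertices gives
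\begin{equation}\label{paths}
d_\ell(m)=\frac2\ell\sum_{j=1}^{\ell-1}\sin^2\frac{j\pi}\ell\,\Big(2\cos\frac{j\pi}\ell\Big)^{2m}.
\end{equation}

\begin{thm}\label{main}
Let $\A$ satisfy all multilinear identities of $M$.

\emph{(a)} There are $\ell\in\{1,p,p^2,\ldots,\infty\}$ and $k\ge0$ such that
$$
c_n(\A)=d_\ell(n+1)+O(n^k2^n).
$$
Every such $\ell\ge5$ occurs for a unital algebra $\A_\ell$.

\emph{(b)} The limit $\exp(\A)$ exists. As $\A$ varies, its set of values is exactly
$$
\{0,1,2,4\}\ \cup\ \{4\cos^2(\pi/p^e)\ :\ p^e\ge5\}.
$$
\end{thm}

The number $4\cos^2(\pi/p^e)$ has degree $p^{e-1}(p-1)/2\ge2$ over $\mathbb Q$ when $p^e\ge5$. So Conjecture \ref{amitsur} fails over $F$, the exponents have unbounded degree, and they accumulate at $4$. We do not decide whether the limit exists for every PI-algebra.

We begin by turning polynomials into diagrams. Let $W=F^2$ have basis $e_1,e_2$, and put $\omega=e_1\ot e_2-e_2\ot e_1$. Let $\SM_m\subset W^{\ot2m}$ be the space of invariants of the algebraic group $SL_2$. A diagram of $m$ chords on $2m$ points gives an invariant, with one factor $\omega$ for each chord. In every characteristic the non-crossing diagrams form a basis of $\SM_m$ \cite{DP}. Hence $\SM_m$ is the Kauffman bracket skein module of the disk with $2m$ boundary points, at $A=-1$. Up to sign, a cup inserts $\omega$, a cap contracts two factors, and a crossing transposes them.

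A \emph{tensor ideal} is a sequence $J$ of subspaces $J_m\subset\SM_m$, $m\ge0$, that is stable under cups and caps. Equivalently, it is stable under all equivariant maps $W^{\ot2m}\to W^{\ot2m'}$. Write $J(g)$ for the tensor ideal generated by $g$.

A multilinear polynomial in $x_1,\ldots,x_n$ defines an equivariant map $M^{\ot n}\to M$. Since $M=W\ot W^*$ and $W^*\cong W$, this map is an element of $\SM_{n+1}$. Let $R_n\subset\SM_{n+1}$ be the space of all such elements. For $g\in R_r$, $r\ge1$, let $I_n(g)\subset R_n$ be spanned by the multilinear polynomials
\begin{equation}\label{conseq}
w_0\,g(w_1,\ldots,w_r)\,w_{r+1},
\end{equation}
where the $w_i$ are non-empty words. Each of them is the image of $g$ under an equivariant map, even if empty words are allowed. In particular $I_n(g)\subset J(g)_{n+1}$.

Call a sequence of vector spaces $U_n$ \emph{small} if $\dim U_n=O(n^k2^n)$ for some $k$. We deduce Theorem \ref{main} from three lemmas, which occupy Sections \ref{s3}, \ref{s4} and \ref{s5}.

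\begin{lemma}\label{l1}
For each $\ell=p^e$, $e\ge0$, there is a tensor ideal $J^\ell$ with $\dim\SM_m/J^\ell_m=d_\ell(m)$ for all $m$. It is generated by one element. The only other tensor ideal is $J^\infty=0$.
\end{lemma}

\begin{lemma}\label{l2}
For every $g\in R_r$, the sequence $J(g)_{n+1}/I_n(g)$ is small.
\end{lemma}

\begin{lemma}\label{l3}
Let $\A$ be as in Theorem \ref{main}, and suppose that its multilinear identities generate the tensor ideal $J^\ell$ with $\ell\le4$. Then either $c_n(\A)\ge2^{n-1}$ for all $n\ge1$, or $c_n(\A)$ is polynomially bounded.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
(a) The polynomial $x_1$ is the identity map of $M$, so $J(x_1)_{n+1}=\SM_{n+1}$. By Lemma \ref{l2}, $\SM_{n+1}/R_n$ is small.

Let $I_n\subset R_n$ be the image of the multilinear identities of $\A$ of degree $n$. By Lemma \ref{l1} these spaces generate some $J^\ell$. Since $J^\ell$ has a single generator, it is a finite sum of tensor ideals $J(g)$ with $g\in\bigcup_rI_r$. For such $g$ we have $I_n(g)\subset I_n$, so $J^\ell_{n+1}/I_n$ is small by Lemma \ref{l2}. The estimate now follows from
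$$
c_n(\A)=\dim R_n/I_n=d_\ell(n+1)+\dim J^\ell_{n+1}/I_n-\dim\SM_{n+1}/R_n .
$$

Conversely, fix $\ell$. Let $\A_\ell$ be the free unital algebra on $x_1,x_2,\ldots$ modulo the T-ideal generated by all multilinear polynomials $g$ whose images lie in $J^\ell$. This T-ideal is the ideal of identities of $\A_\ell$, and it contains the multilinear identities of $M$. It is spanned by the polynomials \eqref{conseq} with arbitrary words $w_i$. These are multihomogeneous, and the multilinear ones have their images in $J^\ell$. Hence
$$
c_n(\A_\ell)=\dim R_n/(R_n\cap J^\ell_{n+1}),
$$
which differs from $d_\ell(n+1)$ by at most $\dim\SM_{n+1}/R_n$.

(b) If $5\le\ell<\infty$, then $4\cos^2(\pi/\ell)>2$, so (a) and \eqref{paths} give $\exp(\A)=4\cos^2(\pi/\ell)$. If $\ell=\infty$, then $\exp(\A)=4$. If $\ell\le4$, then $c_n(\A)=O(n^k2^n)$. Once a codimension vanishes, so do all later ones. Lemma \ref{l3} therefore shows that $\exp(\A)$ exists and is $0$, $1$ or $2$. These values are taken by the strictly upper triangular, the scalar and the upper triangular matrices in $M$.
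\end{proof}

For $p\ge5$, three identities suffice to define a counterexample. We write $a\circ b=ab+ba$, and $t$ for the trace on $M$.

\begin{cor}
Let $F$ be infinite and $p\ge5$. The free algebra of countable rank in the variety
$$
\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\,x_{\sigma1}x_{\sigma2}x_{\sigma3}x_{\sigma4}=0,\quad
\big[[x_1,x_2]\circ[x_3,x_4],x_5\big]=0,\quad x^p=0
$$
has exponent $4\cos^2(\pi/p)$. For $p=5$ this is $(3+\sqrt5)/2$.
\end{cor}

\begin{proof}
Over such a field the first two identities generate the identities of $M$ \cite{CK}. The multilinear consequences of $x^p$ are those of $g=\sum_{\sigma\in S_p}x_{\sigma1}\cdots x_{\sigma p}$. By the preceding proof it suffices to show that $J(g)=J^p$.

On matrix units, $g(e_{12},e_{22},\ldots,e_{22})=(p-1)!\,e_{12}\ne0$. So $J(g)=J^\ell$ is non-zero in degree $p+1$. This forces $\ell-1\le p+1$, that is, $\ell\in\{1,p\}$.

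The space $J(g)_0$ is spanned by the traces of the operators $c\tau$ on $W^{\ot(p+1)}$, where $\tau\in S_{p+1}$ and $c$ is the sum of all $(p+1)$-cycles. We compute them over $\mathbb Q$. The element $c$ is the product of the non-zero Jucys-Murphy elements. It acts by $p!$ on the Specht module of shape $(p+1)$, by $-(p-1)!$ on that of shape $(p,1)$, and by zero on the other two-row shapes. The shape $(p,1)$ has multiplicity $p$ in $(\mathbb Q^2)^{\ot(p+1)}$. So every trace is divisible by $p$. Thus $J(g)_0=0$ and $\ell\ne1$.
\end{proof}

\section{Proof of Lemma \ref{l1}}\label{s3}

We obtain $J^\ell$ from the kernel of a Gram matrix in characteristic zero.\footnote{In the language of tilting modules Lemma \ref{l1} is known. See \cite{Co} for the classification of the ideals, and \cite{BEO} for the quotients and their lifts to characteristic zero. The ranks in Lemma \ref{rank} go back to \cite{Jo}. The uniqueness argument adapts that of \cite{GW}, and its binomial condition is a case of \cite[\S24]{Ja}.}
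Put $J^1_m=\SM_m$, and assume $\ell=p^e>1$. Let $\zeta\in\mathbb C$ be a root of unity of order $\ell$ if $p$ is odd, and of order $4\ell$ if $p=2$. Let $\mathcal O$ be the localization of $\mathbb Z[\zeta]$ at the prime $(1-\zeta)$. It is a discrete valuation ring with residue field $\mathbb F_p$. Set $A=-\zeta$. Then $A^4$ has order $\ell$, and $A$ reduces to $-1$.

Let $\SM_m(\mathcal O)$ be the skein module of the disk with $2m$ points over $\mathcal O$. It is free on the non-crossing diagrams, and $\SM_m(\mathcal O)\ot F=\SM_m$. Define $\langle b,b'\rangle=(-A^2-A^{-2})^c$, where $c$ is the number of circles obtained by gluing the diagram $b$ to the mirror image of $b'$.

\begin{lemma}\label{rank}
This form has rank $d_\ell(m)$ over $\mathbb Q(\zeta)$.
\end{lemma}

\begin{proof}
We use the standard properties of the Jones-Wenzl idempotents $f_j$ from \cite[Chapter 13]{Li}. Put
$$
\Delta_j=(-1)^j\,\frac{A^{2(j+1)}-A^{-2(j+1)}}{A^2-A^{-2}}.
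$$
Then $\Delta_j\ne0$ for $0\le j\le\ell-2$, so $f_0,\ldots,f_{\ell-1}$ are defined. Any closed diagram containing $f_{\ell-1}$ is a multiple of $\Delta_{\ell-1}=0$. Hence every element containing $f_{\ell-1}$ is a null vector.

A Dyck path $\gamma$ of height at most $\ell-2$ defines an element $b_\gamma$ as follows. Read the boundary points in order, carrying along a bundle of strands. At an up step, the strand from the current point joins the bundle. At a down step, it is connected to the nearest strand of the bundle. After each step, put $f_j$ on the bundle, where $j$ is the current height.

For $1\le j\le\ell-2$, Wenzl's recursion writes $f_j\ot1$ as the sum of $f_{j+1}$ and a term passing through $f_{j-1}$. Apply it to the strands at the boundary points one after another. A term that ends at a positive height is zero, because caps kill $f_j$. So the $b_\gamma$ span modulo elements containing $f_{\ell-1}$.

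If $\gamma$ and $\gamma'$ have different heights after some step, the larger of the two idempotents meets a cap, and $\langle b_\gamma,b_{\gamma'}\rangle=0$. Finally, $\langle b_\gamma,b_\gamma\rangle$ is the product of the numbers $\Delta_j/\Delta_{j-1}$ over the down steps $j\to j-1$ of $\gamma$, which is not zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l1}]
Let $N_m\subset\SM_m(\mathcal O)$ be the kernel of the form. The quotient by $N_m$ is torsion-free, so $N_m$ is a direct summand. Cups and caps are adjoint to each other, so they preserve the kernels. Therefore $J^\ell_m=N_m\ot F$ is a tensor ideal, and it has codimension $d_\ell(m)$ by Lemma \ref{rank}. Its first non-zero term has $m=\ell-1$.

Now let $J\ne0$ be any tensor ideal, and let $m$ be least with $J_m\ne0$. It remains to show that $m+1$ is a power of $p$, and that $J$ is generated by an element depending only on $m$. For $m=0$ this is clear, so let $m\ge1$.

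An element of $J_m$ is killed by every contraction, so it is a symmetric tensor. It also has weight zero. Hence $J_m$ is spanned by the sum $\theta_m$ of all basic tensors with $m$ factors $e_1$ and $m$ factors $e_2$. Invariance of $\theta_m$ under $e_2\mapsto e_2+ae_1$ gives
$$
\binom{m+j}j\equiv0\pmod p,\qquad 1\le j\le m.
$$
Write $m+1=p^eq$ with $p\nmid q$. If $q>1$, then $j=p^e$ is at most $m$, and Lucas' theorem gives $\binom{m+j}j\equiv q$. So $q=1$.

The only non-crossing diagram that involves $e_1^{\ot m}\ot e_2^{\ot m}$ is the one with $m$ nested chords. It therefore has coefficient $\pm1$ in $\theta_m$. So $\pm\theta_m$, read as an endomorphism $f$ of $W^{\ot m}$, is the identity plus a combination of diagrams that begin with a cap.

Let $y\in J_{m'}$ with $m'\ge m$, and apply $f$ to its first $m$ factors. Then $fy\in J(\theta_m)$, while $y-fy$ lies in the tensor ideal generated by $J_{m'-1}$. Induction on $m'$ gives $J=J(\theta_m)$.
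\end{proof}

\section{Proof of Lemma \ref{l2}}\label{s4}

We first reduce to a statement that does not involve $g$. Let $P$ be the direct sum, over all finite sets of variables, of the spaces of multilinear forms on $M$ in those variables. Make $P$ a commutative algebra by declaring the product of two forms with a common variable to be zero. Each $x_i$ is then an element of $M_2(P)$. The spaces below are graded by finite sets of variables and are stable under renaming the variables. A subscript $n$ denotes the component of $\{x_1,\ldots,x_n\}$, and a graded space is small if these components are.

Let $R\subset M_2(P)$ be the unital algebra generated by the $x_i$; its components are the spaces $R_n$ above. Let $Z\subset P$ be the unital algebra generated by the $t(x_i)$, and put $T=ZR$. The Cayley-Hamilton theorem gives, for all $a,b,c\in M_2(P)$ and every commutator $u$,
\begin{align}
a\circ b&=t(a)b+t(b)a+t(ab)-t(a)t(b),\label{ch1}\\
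[a\circ b,c]&=t(a)[b,c]+t(b)[a,c],\label{ch2}\\
t(a)[u,c]&=[a\circ u,c]=[a,c]\circ u+a\circ[u,c].\label{ch3}
\end{align}
By \eqref{ch1} and induction on length, $T$ contains the trace of every word.

For $s\ge1$, let $C^s$ be the algebra of equivariant elements of $M_2(P)^{\ot s}$, the tensor product being over $P$. Thus $C^s_n=\Hom_{SL_2}(M^{\ot n},M^{\ot s})$. A non-crossing diagram joins odd points to even points, that is, copies of $W$ to copies of $W^*$. Hence $C^s$ is spanned by the elements
\begin{equation}\label{span}
t(v_1)\cdots t(v_q)\,(w_1\ot\cdots\ot w_s)\,\pi,
\end{equation}
where the $v_i$ and $w_i$ are words, possibly empty, and $\pi\in S_s$ permutes the factors of $W^{\ot s}$. In particular $C^1=T$ and $C^s=\sum_\pi T^{[s]}\pi$, where $T^{[s]}$ is spanned by the $a_1\ot\cdots\ot a_s$ with $a_i\in T$. Let $B^s$ be the span of the $w_1\ot\cdots\ot w_s$ with non-empty words $w_i$.

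Given $g\in R_r$, put $s=r+2$ and define a $P$-linear map by
$$
\Phi_g(a_0\ot\cdots\ot a_{r+1})=a_0\,g(a_1,\ldots,a_r)\,a_{r+1}.
$$
Left and right multiplication give an isomorphism $M\ot M\cong\End(M)$. So the same formula, with $g$ varying, gives an equivariant isomorphism $M^{\ot s}\cong\Hom(\Hom(M^{\ot r},M),M)$. It identifies $C^s_n$ with the space of all equivariant maps
$$
\Hom(M^{\ot r},M)\longrightarrow\Hom(M^{\ot n},M).
$$
Consequently
\begin{equation}\label{phi}
\Phi_g(C^s_n)=J(g)_{n+1},\qquad \Phi_g(B^s_n)=I_n(g),
\end{equation}
and it suffices to prove that $C^s/B^s$ is small.

A \emph{mark} is an element $[[x,y],z]$ or $[[xy,z],z']$, where $x,y,z,z'$ are variables. Allow the words in \eqref{span} to contain marks as letters, and let $C^{s,j}$ be the span of the elements with at least $j$ marks in all. It is a two-sided ideal of $C^s$. By \eqref{ch1}, $u\circ u'=t(uu')$ is a scalar whenever $u,u'$ are commutators of elements of $T$. Let $H$ be the span of these scalars. The smallness of $C^s/B^s$, and with it Lemma \ref{l2}, is a consequence of the next two lemmas.

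\begin{lemma}\label{many}
We have $C^{s,12s^2}\subset H^{6s}C^s\subset B^s$.
\end{lemma}

\begin{lemma}\label{few}
The space $C^s/C^{s,j}$ is small for all $s$ and $j$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{many}]
Let $K_0$ be the ideal of $R$ generated by all $[[a,b],c]$ with $a,b,c\in R$. Then $K=ZK_0$ is the corresponding ideal of $T$. We prove three statements.\footnote{Absorbing traces into alternating polynomials, as in (iii), is a device of Razmyslov \cite{Ra}. The dual bases in (ii) are familiar from proofs of the Artin-Procesi theorem. In characteristic zero, $\dim T_n/R_n$ is known exactly \cite{Pr}.}

\smallskip
(i) \emph{$H\subset K$ and $K^2\subset HT$.}
The first inclusion follows from \eqref{ch3}. For the second, work modulo $HT$, where any two commutators anticommute. Let $u,u'$ be commutators. Then
$$
0=u\circ[ab,c]=u\circ(a[b,c])+u\circ([a,c]b)=[u,a][b,c]+[u,b][a,c].
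$$
Taking $b=u'$ gives $[u,a][u',c]=-[u,u'][a,c]$. Now $[u,u']=2uu'$. If $p=2$, this element is zero. If $p$ is odd, its product with $[a,c]$ is zero, since it both commutes and anticommutes with $[a,c]$. In either case $[u,a][u',c]=0$. Hence also
$$
[u,a]\,b\,[u',c]=\big([u,ab]-a[u,b]\big)[u',c]=0,
$$
and $K^2$ vanishes modulo $HT$.

\smallskip
(ii) \emph{$H\pi\subset T^{[s]}$ for every transposition $\pi$.}
The form $t(a[b,c])$ is a non-zero alternating form on $M/F$. So there is a determinant form $D$ on the four-dimensional space $M$ with $D(1,a,b,c)=t(a[b,c])$. In particular
\begin{equation}\label{hd}
u\circ[b,c]=D(1,u,b,c).
\end{equation}
The form $D$ is invariant, so $D(a,b,c,d)=t(a\,\beta(b,c,d))$ for some $\beta\in T_3$. By Cramer's rule, for $a_1,\ldots,a_4\in T$ there are $b_1,\ldots,b_4\in T$ with
$$
D(a_1,\ldots,a_4)\,v=\sum_i t(vb_i)\,a_i\qquad\text{for all }v\in M_2(P).
$$
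The map sending $a\ot b$ to the operator $v\mapsto t(vb)a$ is an isomorphism, and it sends the transposition $\pi=\sum e_{ij}\ot e_{ji}$ to the identity. So $D(a_1,\ldots,a_4)\pi=\sum_ia_i\ot b_i$, and (ii) follows from \eqref{hd}.

\smallskip
(iii) \emph{$H^5T\subset R$.}
By \eqref{ch3}, $t(a)K_0\subset R$ for $a\in R$. If $p=2$, then $a\circ u=[a,u]$, so even $t(a)K_0\subset K_0$. Thus $K=K_0$, and (iii) follows from (i).

Let $p$ be odd, and let $\DD$ be the span of the $D(a_1,\ldots,a_4)$ with $a_i\in R$. Left multiplication by $a$ on $M_2(P)$ has trace $2t(a)$, so
$$
2t(a)\,D(a_1,\ldots,a_4)=\sum_iD(a_1,\ldots,aa_i,\ldots,a_4).
$$
Hence $Z\DD=\DD$, and $H\subset\DD$ by \eqref{hd}. The scalar matrix $D(x_1,\ldots,x_4)$ lies in $T_4$. So $D(a_1,\ldots,a_4)$ is a sum of elements of $R$, each multiplied by at most four traces $t(a_i)$. Each factor $K_0$ absorbs one trace, whence $\DD K_0^4\subset R$. Therefore
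$$
H^5T\subset\DD K^4=\DD ZK_0^4=\DD K_0^4\subset R .
$$

\smallskip
We now combine these statements. The map $a\mapsto\bar a=t(a)-a$ is an anti-automorphism of $T$ preserving $K$. So if a word $v$ has $m$ marks, then $t(v)=v+\bar v\in K^m$. An element \eqref{span} with $12s^2$ marks thus lies in some $(K^{m_1}\ot\cdots\ot K^{m_s})\pi$ with $\sum m_i=12s^2$, where $K^0=T$. One of the $m_i$ is at least $12s$, so the element lies in $H^{6s}C^s$ by (i).

Every permutation is a product of fewer than $s$ transpositions, so $H^sC^s\subset T^{[s]}$ by (ii). Elements of $H^5T$ have no constant term, so by (iii) they are combinations of non-empty words. Placing five factors $H$ in each tensor factor gives $H^{5s}T^{[s]}\subset B^s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{few}]
We first reduce to $j=1$. For marks $k_1,\ldots,k_j$, define $\Gamma:C^{s+j}\to C^s$ by multiplying by $1^{\ot s}\ot k_1\ot\cdots\ot k_j$ and taking the trace over the last $j$ factors. Any element \eqref{span} containing these marks is the image under $\Gamma$ of an element in the remaining variables, obtained by cutting the marks out. On elements \eqref{span}, $\Gamma$ only concatenates words and closes some of them into traces. So $\Gamma(C^{s+j,1})\subset C^{s,j+1}$.

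In degree $n$ there are at most $(2n^4)^j$ choices of $k_1,\ldots,k_j$. Hence $C^{s,j}/C^{s,j+1}$ is small if $C^{s+j}/C^{s+j,1}$ is. It is therefore enough to treat $C^s/C^{s,1}$ for every $s$.

Let $Q$ be the image of $T^{[s]}$ in $C^s/C^{s,1}$. The whole quotient is $\sum_\pi Q\pi$, so we must show that $Q$ is small. Write $a^{(i)}$ for $a$ placed in the $i$-th tensor factor. The algebra $Q$ is generated by the $t(x)$ and the $x^{(i)}$, where $x$ runs over the variables. The elements $t(x)$ and $[x,y]^{(i)}$ are central in $Q$.

Put $\varepsilon=1$ if $p=2$, and $\varepsilon=0$ otherwise. For $i\ge2$ put $\sigma_i(y)=y^{(1)}+y^{(i)}-t(y)$. We claim that for all variables $x,y,z,z'$ we have, in $Q$,
\begin{align}
\big([x,y]^{(i)}+\varepsilon\,t(x)t(y)\big)\,[z,z']^{(i)}&=0,\qquad 1\le i\le s,\label{r1}\\
\big(x^{(1)}-x^{(i)}\big)\,\sigma_i(y)\,\sigma_i(z)&=0,\qquad 2\le i\le s.\label{r2}
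\end{align}

To prove \eqref{r1} we omit the superscript. If $p$ is odd, \eqref{ch3} with $u=[x,y]$, $a=z$, $c=z'$ gives $2[x,y][z,z']=0$. If $p=2$, \eqref{ch2} gives $t(a)[z,z']=t(z)[a,z']$ for $a=x$, $a=y$ and $a=xy$. Hence
$$
t(xy)[z,z']=t(z)\big(x[y,z']+[x,z']y\big)=\big(t(y)x+t(x)y\big)[z,z'],
$$
and \eqref{r1} follows from \eqref{ch1}.

To prove \eqref{r2}, let $E=1-\pi$, where $\pi$ transposes the factors $1$ and $i$. The element $\sigma_i(y)$ commutes with $E$ and kills $\omega$ placed in these two factors. So $E\sigma_i(y)=\sigma_i(y)E=0$, and consequently $Ea^{(i)}\sigma_i(y)=E[a,y]^{(i)}$ for all $a$. Since $x^{(1)}-x^{(i)}=x^{(1)}E-Ex^{(i)}$, the left side of \eqref{r2} equals $-E[[x,y],z]^{(i)}$. This lies in $C^{s,1}$.

We finish with a counting rule. Suppose that $\alpha$ and $\beta$ are central homogeneous elements with $\alpha\beta=0$, however their variables are named. Let $(\alpha)$ be the ideal generated by all renamings of $\alpha$, and let $a$ be the degree of $\alpha$. Then
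$$
\dim Q_n\le\dim\big(Q/(\alpha)\big)_n+n^a\dim\big(Q/(\beta)\big)_{n-a}.
$$
So $Q$ is small if both quotients are. The rule holds equally in the algebras derived from $Q$ below.

Applying it to \eqref{r1} for each $i$, we may assume that $[x,y]^{(i)}=\lambda_i\,t(x)t(y)$ with constants $\lambda_i$. Filter the resulting algebra by giving degree one to the $x^{(i)}$ and degree zero to the $t(x)$. The associated graded algebra has the same dimensions and is commutative. By \eqref{r2} it satisfies
$$
\big(x^{(1)}-x^{(i)}\big)\big(y^{(1)}+y^{(i)}\big)\big(z^{(1)}+z^{(i)}\big)=0 .
$$
Applying the rule twice for each $i\ge2$, we may assume that $x^{(i)}=\pm x^{(1)}$. What remains is a commutative algebra with two generators, $t(x)$ and $x^{(1)}$, for each variable. Its $n$-th component has dimension at most $2^n$.
\end{proof}

\section{Proof of Lemma \ref{l3}}\label{s5}

We keep the notation of Section \ref{s4}. Let $I\subset R$ be the ideal formed by the multilinear identities of $\A$, and regard $J=J^\ell$ as a graded subspace of $T$. Assume that $c_n(\A)<2^{n-1}$ for one $n\ge1$, which we fix. We show in three steps that $\dim(R/I)_m$ is polynomially bounded in $m$.\footnote{In characteristic zero the gap between polynomial and exponential growth is due to Kemer; see \cite[Chapter 7]{GZb}.}

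\smallskip
(i) \emph{A power of $K_0$ lies in $I$.}
We first check that $[[x,y],z]\in J$. For $\ell\le2$ this holds because $d_\ell(4)=0$. For $\ell=3$, the substitution $x=y=1$ induces a surjection $\SM_3/J_3\to\SM_1/J_1$ of one-dimensional spaces. It kills $[x,y]$, so $[x,y]\in J$.

For $\ell=4$ we have $p=2$. The operator $(12)+(13)+(23)$ on $W^{\ot3}$ then has entry $1$ between any two basic tensors of equal weight, so it is the generator $\theta_3$ of $J$. As an element of $T_2$ it is
$$
t(x)y+t(y)x+t(xy)=[x,y]+t(x)t(y).
$$
Its commutator with $z$ is $[[x,y],z]$.

In all cases $K\subset J$ by \eqref{phi}. Recall that $J$ is a finite sum of tensor ideals $J(g)$ with $g\in I$. Applying the maps $\Phi_g$ to Lemma \ref{many} gives $H^NJ\subset I$ for some $N$. Since $K^2\subset HT$, we obtain $K_0^{2N+1}\subset H^NK\subset I$.

\smallskip
(ii) \emph{A power of the commutator ideal $L$ of $R$ lies in $I$.}
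Write $x_S$ for the product of the $x_i$, $i\in S$, in increasing order. For each subset $S=\{i_1<\cdots<i_{2q}\}$ of $\{1,\ldots,n\}$ of even size, with complement $S^c$, consider
$$
x_{S^c}\,[x_{i_1},x_{i_2}]\cdots[x_{i_{2q-1}},x_{i_{2q}}].
$$
There are $2^{n-1}$ such polynomials, so a non-trivial combination of them is an identity of $\A$. Choose $S$ minimal among the sets with non-zero coefficient, and substitute commutators of new variables for the $x_i$ with $i\notin S$. All other terms fall into $K_0$. So a product of commutators of distinct variables lies in $I+K_0$. Commutators are central modulo $K_0$, so a power of $L$ lies in $I+K_0$. Now apply (i).

\smallskip
(iii) \emph{Each $(L^j+I)/(L^{j+1}+I)$ has polynomial growth.}
There are $2^{n-1}$ monomials $x_S\,x_n\,x_{S'}$ with $S\sqcup S'=\{1,\ldots,n-1\}$. So a non-trivial combination $h$ of them is an identity of $\A$. Encode each monomial by a string of length $n-1$ in two letters, left $<$ right, recording the side on which each variable stands. Let $\nu$ be the lexicographically greatest string that occurs in $h$.

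In degree $m$, our quotient is spanned by the products $w_0u_1w_1\cdots u_jw_j$, where the $u_i$ are commutators of variables and the $w_i$ are words. The order of the variables inside each $w_i$ is immaterial. Fix $u_1,\ldots,u_j$, in one of at most $m^{2j}$ ways. A product is then encoded by a string in the letters $0,\ldots,j$, which records for each remaining variable, in increasing order, the word that contains it.

Suppose that this string has a subsequence equal to $\nu$ written in two letters $i<i'$. Apply $h$ to the corresponding variables, with $x_n$ replaced by $u_{i+1}w_{i+1}\cdots u_{i'}$. This expresses the product through products with lexicographically smaller strings. Hence the strings without such a subsequence suffice to span.

In such a string, two given distinct letters occur consecutively, in a given order, fewer than $n$ times. Otherwise every string of length $n-1$ in those two letters would be a subsequence. So the number of maximal constant blocks is bounded independently of $m$, and the number of these strings is polynomially bounded.

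\smallskip
By (ii), only finitely many of the quotients in (iii) are non-zero. Their dimensions in degree $m$ add up to $c_m(\A)$, which proves Lemma \ref{l3}.\qed

\end{document}
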